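\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Hit}{\mathrm{Hit}_n(S)}
\newcommand{\Mod}{\mathrm{Mod}(S)}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ol}{\overline}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[The Boundary of the Hitchin Component]{The Domain of Discontinuity in the Boundary of the Hitchin Component}
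\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burger, Iozzi, Parreau and Pozzetti found an open subset of the Weyl chamber length boundary of the $\PSL_n(\R)$-Hitchin component of a closed surface on which the mapping class group acts properly discontinuously. For $n=2$ this set is empty. We show that for every $n\geq 3$ it is dense and connected. We also show that the symplectic volume rescales to an invariant measure on the cone over the boundary, generalizing the Thurston measure, and that the cone over the domain of discontinuity has full measure. Thus Masur's ergodicity theorem fails completely for $n\geq3$. In suitable piecewise linear coordinates, the complement of the domain lies in countably many rational subspaces of codimension $n-1$, and this codimension is sharp. As applications, we find the volume growth of the quotient of the Hitchin component by the mapping class group, and the decay of entropy along every irrational ray.
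\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq2$, with fundamental group $\Gamma$ and mapping class group $\Mod$. The action of $\Mod$ on a space of representations of $\Gamma$ can often be understood from its action at infinity. The model is Teichm\"uller space, whose Thurston boundary consists of projective measured laminations. The action on this boundary is minimal, and Masur \cite{Ma} proved that the action on measured laminations is ergodic for the Thurston measure.

The Hitchin component $\Hit$ is the analogue of Teichm\"uller space for $\PSL_n(\R)$. It is a cell of dimension
\[
D=(n^2-1)(2g-2)
\]
by \cite{Hi}, and it carries Goldman's invariant symplectic form. Extending work of Morgan--Shalen \cite{MS}, Parreau \cite{Pa} compactified it by recording the growth of eigenvalues. We write $\partial\Hit$ for her boundary. Related tropical constructions appear in \cite{Al,FG,Le}.

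Burger--Iozzi--Parreau--Pozzetti \cite{BIPP} showed that the boundary points of positive systole form an open set $\Omega\subset\partial\Hit$ on which $\Mod$ acts properly discontinuously. This set is empty for $n=2$, and they gave examples in higher rank where it is not. Zhang \cite{Zh} had found sequences in $\Hit$ whose entropy tends to zero, and for $n=3$ Reid \cite{Re} describes boundary points coming from cubic differentials. These works leave the question of how large $\Omega$ is in general. Is proper discontinuity exceptional, or is it the typical behavior at infinity?

We answer this question as follows.

\begin{theorem}\label{intro-thm}
Let $n\geq3$.
\begin{enumerate}
\item The domain of discontinuity $\Omega$ is connected and dense in $\partial\Hit$.
\item The rescaled symplectic volume of $\Hit$ converges to a $\Mod$-invariant Radon measure $\nu$ whose support is the cone over $\partial\Hit$. The cone over $\Omega$ has full $\nu$-measure.
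\item The cone over $\partial\Hit$ is the image of a $D$-dimensional rational convex polyhedral cone under a proper piecewise linear map. The points that do not map into the cone over $\Omega$ lie in countably many rational subspaces of codimension $n-1$, and they include one such subspace.
\end{enumerate}
\end{theorem}

The three parts are contained in Theorems \ref{onto-thm}, \ref{measure-thm} and \ref{main-thm}. From them we obtain the following corollary. Here $\|\rho\|$ is the total length, with respect to $\rho$, of a fixed filling system of curves.

\begin{corollary}\label{intro-cor}
Let $n\geq3$.
\begin{enumerate}
\item The image of $\{\rho\mid \|\rho\|\leq L\}$ in $\Hit/\Mod$ has volume asymptotic to $cL^D$ as $L\to\infty$, where $0<c<\infty$.
\item Along every ray $L\mapsto Lx$ in the coordinates of Section \ref{coordinates} that lies in no proper rational subspace, the entropy is asymptotic to $h_x/L$, where $0<h_x<\infty$.
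\end{enumerate}
\end{corollary}

Part (1) refines the theorem of Choi--Jung \cite{CJ} that the total volume is infinite.

In Section \ref{coordinates} we use total positivity to extend the coordinates of Fock--Goncharov \cite{FG} and Bonahon--Dreyer \cite{BD} to the boundary. By \cite{BIPP}, a boundary point outside $\Omega$ either gives length zero to a simple closed curve or determines a filling measured lamination. The first case is treated in Section \ref{volume}, by computing one volume in two coordinate systems. The second is treated in Section \ref{triple}, where we show that a filling lamination forces certain triple ratios to grow at the same rate on all ideal triangles. This condition is vacuous exactly when $n=2$.

\section{Compactification of Hitchin Components}\label{compactification}

Until Section \ref{triple} we allow $n\geq2$. Fix a hyperbolic metric on $S$, and identify $\partial\Gamma$ with its oriented circle at infinity. Let $\fa=\{H\in\R^n\mid \sum H_i=0\}$ and $\omega_k(H)=H_1+\cdots+H_k$. For $\rho\in\Hit$ and $\eta\in\Gamma$, let $\lambda_\rho(\eta)\in\fa$ list, in decreasing order, the logarithms of the moduli of the eigenvalues of $\rho(\eta)$. The differences of consecutive entries are the \emph{gaps} of $\rho(\eta)$. We give $\fa^\Gamma$ the product topology.

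\begin{definition}
Let $\cY\subset\fa^\Gamma$ be the closure of $\{\lambda_\rho/L\mid \rho\in\Hit,\ L>0\}$, and let $\cL\subset\cY$ be the set of limits of sequences $\lambda_{\rho_j}/L_j$ with $L_j\to\infty$. The \emph{Weyl chamber length boundary} is $\partial\Hit=(\cL\setminus\{0\})/\R_{>0}$.
\end{definition}

For $\xi\in\cY$ put
\[
\ell_\xi(\eta)=2\sum_{k=1}^{n-1}\omega_k(\xi(\eta)).
\]
This is comparable to any norm of $\xi(\eta)$. The \emph{systole} of $\xi$ is $\inf_{\eta\neq1}\ell_\xi(\eta)$. Let $\cL^+\subset\cL$ be the set of points of positive systole, so that $\Omega=\cL^+/\R_{>0}$.

Each $\rho\in\Hit$ has a continuous equivariant map $F$ from $\partial\Gamma$ to the variety of full flags, which sends cyclically ordered tuples to positive tuples \cite{La,FG}. Choose a generator of the top exterior power of each subspace $F^k(a)$, denote it by the same symbol, and set
\begin{align*}
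\Delta_k(a,b)&=\log\bigl|F^k(a)\wedge F^{n-k}(b)\bigr|,\\
\beta_k(a,b;c,d)&=\Delta_k(a,c)+\Delta_k(b,d)-\Delta_k(a,d)-\Delta_k(b,c).
\end{align*}
The cross ratio $\beta_k$ does not depend on the generators. If $a,b,c,d$ are cyclically ordered, then
\begin{equation}\label{positive}
\beta_k(a,b;c,d)\geq0.
\end{equation}
Indeed, by positivity there is a basis in which $F(b),F(c)$ are the ascending and descending coordinate flags and $(F(a),F(d))=(AF(b),AF(c))$, where $A$ is the product of an upper and a lower unipotent totally nonnegative matrix. Then $e^{\beta_k}$ is a product of two principal minors of $A$, and these are at least $1$ by the Cauchy--Binet formula.

A \emph{geodesic current} is a $\Gamma$-invariant Radon measure on the set of unoriented geodesics of the universal cover. We use the following facts from \cite{Bo,Ot}. The intersection form $i$ on currents is continuous, weighted closed geodesics are dense, and a current is determined by its intersections with closed geodesics. Moreover, if $\Phi$ is a finite filling system of closed geodesics, then $\mu\mapsto\sum_{\eta\in\Phi}i(\mu,\eta)$ is proper and vanishes only at $0$.

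\begin{theorem}[\cite{MZ}, building on \cite{La2}]\label{current-thm}
For each $\rho\in\Hit$ there is a current $\mu_\rho$ such that
\[
\mu_\rho([a,b]\times[c,d])=\sum_{k=1}^{n-1}\beta_k(a,b;c,d)
\]
for all cyclically ordered $a,b,c,d$, and $i(\mu_\rho,\eta)=\ell_{\lambda_\rho}(\eta)$ for all $\eta\neq1$.
\end{theorem}

Fix $\Phi$, and put $\|\xi\|=\sum_{\eta\in\Phi}\ell_\xi(\eta)$ and $\|\rho\|=\|\lambda_\rho\|$. By the facts above, each $\xi\in\cY$ determines a unique current $\mu_\xi$ with $i(\mu_\xi,\cdot)=\ell_\xi$, and $\xi\mapsto\mu_\xi$ is continuous. Also $\ell_\xi(\eta)\leq C_\eta\|\xi\|$. Hence $\|\cdot\|$ is proper on $\cY$. It is proper on $\Hit$ as well, because a set of characters on which the eigenvalues of each element are bounded is relatively compact \cite{Pa}.

\begin{theorem}[\cite{BIPP}]\label{bipp-thm}
Every non-zero current $\mu$ has one of the following properties:
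\begin{enumerate}
\item $i(\mu,\eta)$ is bounded below by a fixed positive multiple of the hyperbolic length of $\eta$, for all closed geodesics $\eta$;
\item $i(\mu,\eta)=0$ for some simple closed geodesic $\eta$;
\item $\mu$ is a measured lamination whose support is minimal and crosses every closed geodesic.
\end{enumerate}
Moreover, $\Omega$ is open and $\Mod$ acts properly discontinuously on it.
\end{theorem}

\begin{remark}\label{uniform}
If $\xi\in\cL^+$, then $\mu_\xi$ is of type (1), since measured laminations have systole zero. So $i(\mu_\xi,\cdot)$ is positive on all non-zero currents. As the space of projective currents is compact, $\ell_{\xi'}(\eta)/\ell_\xi(\eta)\to1$ uniformly in $\eta\neq1$ when $\xi'\to\xi$ in $\cY$.
\end{remark}

\section{Coordinates on the Boundary}\label{coordinates}

Let $\gamma$ be a simple closed geodesic. Choose an ideal triangulation of $S\setminus\gamma$ with vertices at the two sides $p_1,p_2$ of $\gamma$, and spin it around $\gamma$, with the same handedness on both sides. The result is a maximal geodesic lamination $\cT$ with one closed leaf, $6g-6$ infinite leaves and $4g-4$ triangles.

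We recall the associated coordinates. Mark in each triangle the lattice points $(a,b,c)$ with $a+b+c=n$, other than the three vertices. A point on a side is shared by the two adjacent triangles. To $\rho\in\Hit$ one attaches the logarithm of a triple ratio of flags at each interior point, and the logarithm of a double ratio at each point on a leaf. Call this collection of numbers $y$. For $1\leq k\leq n-1$, let $s_k(p_i)$ be the sum, over all spikes at $p_i$, of the coordinates at lattice distance $k$ from the spike, where each end of a leaf is counted once. The group $\fa$ acts on $\Hit$ by twisting along $\gamma$.

\begin{theorem}[\cite{BD,FG,Go,SWZ,SZ}]\label{coord-thm}
For the appropriate handedness, the following hold.
\begin{enumerate}
\item The map $\rho\mapsto y$ is a principal $\fa$-bundle, for the twist action, over the cone defined by $s_k(p_1)=s_{n-k}(p_2)>0$ for $1\leq k\leq n-1$.
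\item The $s_k(p_1)$ are the gaps of $\rho(\gamma)$. Up to a linear isomorphism they form the moment map of the twist action.
\item The symplectic volume is a constant multiple of the product of Lebesgue measure on the base and Lebesgue measure on the fibers.
\end{enumerate}
\end{theorem}

Part (3) holds because the symplectic form has constant coefficients in the coordinates of \cite{SWZ,SZ}. These consist of $y$ and of functions that are translated by the twist action.

We now describe the matrix of $\rho(\eta)$, following \cite[Section 9]{FG}, when the axis of $\eta$ is not a lift of $\gamma$. At each leaf crossed by the axis, we use projective bases whose ascending and descending flags are the flags at the left and right endpoints. Each triangle adjacent to the leaf normalizes such a basis. Across an infinite leaf, the change of basis is a positive diagonal matrix whose logarithm is a rational linear function of $y$. Across a triangle, it is a fixed product of such diagonal matrices and of matrices $I+E_{i,i+1}$, if the two sides share their left endpoint. If they share their right endpoint, the matrices $I+E_{i+1,i}$ are used instead.

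As the axis approaches a lift of $\gamma$, it crosses a periodic sequence of leaves with a common endpoint, say on the left. One period contributes an upper triangular matrix $M=ud$, with $u$ unipotent and $d$ diagonal. The common endpoint is the repelling point of the deck transformation represented by $M$, so the entries of $d$ increase. Therefore
\begin{equation}\label{infinite}
U=\lim_{j\to\infty}M^jd^{-j}=u\,(dud^{-1})\,(d^2ud^{-2})\cdots
\end{equation}
converges. Since $MU=Ud$, the matrix $U$ passes to an eigenbasis at the closed leaf. The same holds with lower triangular matrices if the common endpoint is on the right. In the same way, a product that is infinite to the left passes from an eigenbasis to a basis on the far side of the closed leaf.

The two eigenbases differ by a diagonal matrix. Its signs are constant on the connected space $\Hit$, and they agree at a Fuchsian representation. So the matrix is projectively positive. For one reference crossing of $\gamma$, write it as $e^t$ with $t\in\fa$. Twisting translates $t$. Thus $x=(y,t)$ identifies $\Hit$ with the open cone
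\[
\cP=\{x\in W\mid s_k(p_1)>0\text{ for all }k\}.
\]
Here $W$ is the $D$-dimensional vector space defined by the equations $s_k(p_1)=s_{n-k}(p_2)$, with its evident rational structure. We write $\rho(x)$ for the representation with coordinates $x$. At any other crossing of $\gamma$, the logarithm of the diagonal matrix is $t$, or $-t$ with its entries reversed, plus a rational linear function of $y$.

To summarize, $\rho(x)(\eta)$ is conjugate to a fixed finite product of totally nonnegative matrices of determinant $1$. Each factor is a constant elementary matrix, the exponential of a diagonal rational linear function of $x$, or an infinite product as in \eqref{infinite}. For a recent study of length functions in these coordinates, see \cite{Gu}.

\begin{proposition}\label{trop-prop}
There is a continuous map $\Lambda\colon\ol\cP\to\cL$, $x\mapsto\Lambda_x$, with the following properties, for all $\eta\in\Gamma$ and all $k$.
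\begin{enumerate}
\item $\omega_k(\Lambda_x(\eta))$ is the maximum of finitely many rational linear forms in $x$.
\item The difference $\omega_k(\lambda_{\rho(x)}(\eta))-\omega_k(\Lambda_x(\eta))$ is bounded below on $\cP$. It is also bounded above on the subset $\cP_1$ where all gaps of $\rho(x)(\gamma)$ are at least $1$.
\item There is $c>0$ with $\|\Lambda_x\|\geq c|x|$ on $\ol\cP$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\eta$ is conjugate to a power of $\gamma$, then $\lambda_{\rho(x)}(\eta)$ is linear in $x$, and we take it as $\Lambda_x(\eta)$. Otherwise, represent $\rho(x)(\eta)$ by the product $A$ described above. Its eigenvalues are positive, so $\omega_k(\lambda_{\rho(x)}(\eta))$ differs from $\log\tr\bigwedge^kA$ by at most $\log\binom nk$.

Consider a factor \eqref{infinite}. The matrix $u$ is a finite product of matrices $I+mE_{i,i+1}$, where each $m$ is the exponential of a rational linear form. Conjugation by $d$ multiplies $m$ by $e^{-s}$, where $s$ is a gap of $\rho(x)(\gamma)$. On $\bigwedge^k\R^n$, the matrix $I+mE_{i,i+1}$ acts as $I+mN_i$. Here $N_i$ has entries $0$ and $1$, and lowers the sum of the indices of a basis vector by one. So each term in the expansion of an entry of $\bigwedge^kU$ uses at most $n^2$ of the $N_i$.

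Suppose a term uses them in the periods $j_1<\cdots<j_r$. Moving these periods to $0,\ldots,r-1$ gives another term of the same entry. On $\cP_1$, the original term is at most $\prod_l e^{-(j_l-l+1)}$ times the new one. Let $U'$ be the product of the first $n^2$ periods. It follows that each entry of $\bigwedge^kU$ is at least the corresponding entry of $\bigwedge^kU'$, and on $\cP_1$ is at most $(1-e^{-1})^{-n^2}$ times that entry. The other kinds of infinite product are treated identically.

After all infinite products have been truncated in this way, $\tr\bigwedge^kA$ becomes a non-empty finite sum of exponentials of rational linear forms. Define $\omega_k(\Lambda_x(\eta))$ to be the maximum of these forms. Then (1) and (2) hold. For $x_0\in\cP_1$ and $x\in\ol\cP$, they give
\begin{equation}\label{ray}
\lambda_{\rho(x_0+Lx)}(\eta)=L\Lambda_x(\eta)+O(1)\qquad\text{as }L\to\infty.
\end{equation}
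Hence $\Lambda_x\in\cL$. If $\|\Lambda_x\|=0$, then \eqref{ray} shows that the ray $x_0+Lx$ stays in a compact subset of $\Hit$, so $x=0$. Now (3) follows from homogeneity and compactness.
\end{proof}

The upper bound in (2) fails near the walls of $\cP$. The next lemma lets us move away from them.

\begin{lemma}\label{gap-lem}
There is $R=R(n)$ with the following property. For every totally nonnegative $A\in\mathrm{SL}_n(\R)$ there is $H\in\fa$, with $|H|\leq R$, such that all gaps of $Ae^H$ are at least $1$.
\end{lemma}

\begin{proof}
Let $A_I$ denote the principal minors of $A$, and put $H_I=\sum_{i\in I}H_i$. Then $\tr\bigwedge^k(Ae^H)=\sum_{|I|=k}A_Ie^{H_I}$. Since the eigenvalues are positive, the sum of the $k$ largest of their logarithms is within $n$ of $\max_{|I|=k}(\log A_I+H_I)$. So the $k$th gap is within $4n$ of one of the numbers
\[
\log\frac{A_J^2}{A_IA_K}+(2H_J-H_I-H_K),\qquad |I|+1=|J|=|K|-1=k,
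\]
formed from non-zero minors. The linear form in parentheses is non-zero on $\fa$. Indeed, its coefficients sum to zero, and any element of $K\setminus J$ has a negative coefficient.

Thus the $H$ for which one of these numbers has absolute value at most $4n+1$ lie in a bounded number of slabs of bounded width. These slabs cannot cover a ball of sufficiently large radius $R(n)$. For $H$ outside them, every gap has absolute value at least $1$, and gaps are nonnegative.
\end{proof}

\begin{theorem}\label{onto-thm}
If $\gamma$ is non-separating, then $\Lambda\colon\ol\cP\to\cL$ is proper and surjective.
\end{theorem}

\begin{proof}
Properness is Proposition \ref{trop-prop}(3). Choose a simple closed geodesic $\delta$ meeting $\gamma$ once, and apply the product description with $\delta$ as the closed leaf. A bounded twist along $\delta$ multiplies finitely many diagonal factors by bounded positive matrices. As all factors are totally nonnegative, it changes $\lambda_\rho(\eta)$ by an amount bounded independently of $\rho$, for each $\eta$. The product for $\rho(\gamma)$ has exactly one factor that depends on the twist. So Lemma \ref{gap-lem} shows that a uniformly bounded twist along $\delta$ moves any $\rho$ into $\cP_1$.

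Consequently each $\xi\in\cL$ is the limit of a sequence $\lambda_{\rho(x_j)}/L_j$ with $x_j\in\cP_1$ and $L_j\to\infty$. By Proposition \ref{trop-prop}, the points $x_j/L_j$ are bounded, and any accumulation point $x$ satisfies $\Lambda_x=\xi$.
\end{proof}

\section{The Symplectic Volume at Infinity}\label{volume}

For $L\geq1$, let $\nu_L$ be the pushforward of $L^{-D}\vol$ under the map $\Hit\to\cY$, $\rho\mapsto\lambda_\rho/L$.

\begin{theorem}\label{measure-thm}
As $L\to\infty$, the measures $\nu_L$ converge weakly to a $\Mod$-invariant Radon measure $\nu$, which is homogeneous of degree $D$ and has support $\cL$. For every choice of $\gamma$ and $\cT$, the measure $\nu$ is a positive multiple of the pushforward of Lebesgue measure under $\Lambda$.
\end{theorem}

\begin{proof}
Let $f$ be a continuous function on $\cY$ with compact support. By Theorem \ref{coord-thm}(3), there is a constant $\kappa>0$ with
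\[
\int f\,d\nu_L=\kappa\int_\cP f\bigl(\lambda_{\rho(Lx)}/L\bigr)\,dx.
\]
By Proposition \ref{trop-prop}, the integrand converges pointwise to $f(\Lambda_x)$. The same proposition gives $\|\rho(Lx)\|/L\geq c|x|-C$ on all of $\cP$, so the integrands are supported in one bounded set. Dominated convergence gives $\nu_L\to\kappa\Lambda_*(dx)$.

The measures $\nu_L$ are invariant and do not involve $\gamma$ or $\cT$, so the same is true of their limit. Homogeneity is clear from the formula, and the support is $\cL$ by Theorem \ref{onto-thm}.
\end{proof}

\begin{example}
When $n=2$, the space $\cL$ is the space of measured laminations. The measure $\nu$ is the usual limit of the Weil--Petersson volume, which is a multiple of the Thurston measure.
\end{example}

\begin{proposition}\label{curve-prop}
For every simple closed geodesic $\eta$, the set
\[
Z_\eta=\{x\in\ol\cP\mid\Lambda_x(\eta)=0\}
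\]
is a rational convex polyhedral cone of codimension at least $n-1$ in $W$. The set $Z_\gamma$ is a linear subspace of codimension exactly $n-1$.
\end{proposition}

\begin{proof}
The functions $\omega_k(\Lambda_x(\eta))$ are nonnegative, and they are maxima of rational linear forms. So $Z_\eta$ is a rational convex polyhedral cone. The gaps $s_k(p_1)$ are linearly independent on $W$, because the moment map of a free action is a submersion. This proves the statement about $Z_\gamma$.

For general $\eta$, we estimate
\[
v(\epsilon)=\nu\{\xi\mid\|\xi\|\leq1,\ \ell_\xi(\eta)\leq\epsilon\}
\]
in two ways. First use coordinates whose closed leaf is $\eta$. In them, the two conditions confine $x$ to a bounded set and bound $n-1$ independent linear forms by a multiple of $\epsilon$. Hence $v(\epsilon)\leq C\epsilon^{n-1}$.

Now use the original coordinates, and let $q$ be the codimension of $Z_\eta$. Fix a small ball $B\subset\cP$, and consider the points $z+\epsilon b$, where $b\in B$ and $z$ lies in a small neighborhood of $0$ in $Z_\eta$. They lie in $\cP$, and they fill a set of measure at least $c\epsilon^q$. Since $x\mapsto\Lambda_x(\eta)$ is Lipschitz, they satisfy both conditions for all $\epsilon\leq1$, provided $B$ is close enough to the origin. Hence $v(\epsilon)\geq c'\epsilon^q$. Letting $\epsilon\to0$ gives $q\geq n-1$.
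\end{proof}

\section{Triple Ratios and Filling Laminations}\label{triple}

Let $\Theta$ be the connected space of positively ordered triples in $\partial\Gamma$. For $\rho\in\Hit$, define $\tau_k\colon\Theta\to\R$ by
\begin{align*}
\tau_k(a,b,c)={}&\Delta_k(a,b)+\Delta_k(b,c)+\Delta_k(c,a)\\
&-\Delta_k(b,a)-\Delta_k(c,b)-\Delta_k(a,c).
\end{align*}
This function is independent of the chosen generators, and it is invariant under $\Gamma$ and under cyclic permutations. We have $\Delta_k(b,a)=\Delta_{n-k}(a,b)$, so expanding the definitions gives
\[
\tau_k(a,b,c)-\tau_k(a,b,d)=\beta_{n-k}(a,b;c,d)-\beta_k(a,b;c,d).
\]
By \eqref{positive} and Theorem \ref{current-thm}, the pair $(\tau,\mu)=(\tau_k,\mu_\rho)$ therefore satisfies
\begin{equation}\label{variation}
|\tau(a,b,c)-\tau(a,b,d)|\leq\mu([a,b]\times[c,d])
\end{equation}
for all cyclically ordered $a,b,c,d$.

\begin{lemma}\label{constant-lem}
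Let $\mu$ be a measured lamination whose support is minimal and crosses every closed geodesic. Suppose $\tau\colon\Theta\to\R$ is invariant under $\Gamma$ and under cyclic permutations, and satisfies \eqref{variation}. Then $\tau$ is constant.
\end{lemma}

\begin{proof}
In this proof, a leaf is a leaf of the support of $\mu$ in the universal cover. No leaf projects to a closed geodesic, so $\mu$ has no atoms. Also, each point of $\partial\Gamma$ is an endpoint of at most two leaves. Hence the geodesics with a given endpoint form a null set. By \eqref{variation} and cyclic invariance, $\tau$ is continuous.

Let $(p,q)$ be an oriented leaf, and let $p,q,c,d$ be cyclically ordered. Every geodesic in $[p,q]\times[c,d]$ either crosses this leaf or ends at $p$ or $q$. So this box is null, and $h(p,q)=\tau(p,q,c)$ does not depend on $c$. The function $h$ is continuous and $\Gamma$-invariant on the set of oriented leaves. By minimality, every oriented leaf lies in the orbit closure of $(p,q)$ or in that of $(q,p)$. Thus $h$ takes at most two values.

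Next let $(a,b,c)\in\Theta$ consist of fixed points of non-trivial elements of $\Gamma$. Such triples are dense, and their entries are not endpoints of leaves. An axis ending at $a$ crosses some leaf, and translates of that leaf shrink to $a$. So some leaf separates $a$ from $b$ and $c$. The leaves that do so are nested, and by compactness there is one farthest from $a$. Call it $(p,q)$, labeled so that $p,a,q,b,c$ are cyclically ordered.

Every geodesic in $[b,c]\times[p,a]$ crosses $(p,q)$ or ends at $p$. So \eqref{variation} gives $\tau(b,c,a)=\tau(b,c,p)$. The only leaf in $[c,p]\times[q,b]$ is $(p,q)$ itself, so $\tau(c,p,b)=\tau(c,p,q)$. Together these give $\tau(a,b,c)=h(p,q)$.

Therefore the continuous function $\tau$ takes at most two values on a dense subset of $\Theta$. Since $\Theta$ is connected, $\tau$ is constant.
\end{proof}

We now express $\tau_k$ in coordinates. For a triangle $T$ of $\cT$, with flags $F_1,F_2,F_3$ at the vertices of a lift, consider the $\binom{n+2}2$ symbols
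\[
\log|F_1^a\wedge F_2^b\wedge F_3^c|,\qquad a+b+c=n.
\]
Changing the generators adds a function of the form $f_1(a)+f_2(b)+f_3(c)$. Such a function vanishes only when the $f_i$ are affine with a common slope and their constants satisfy one linear equation. So these functions form a space of dimension $3n$. The formal linear combinations of the symbols that do not depend on the generators thus form a space of dimension $\binom{n+2}2-3n=\binom{n-1}2$.

The logarithms of the $\binom{n-1}2$ triple ratios are independent combinations of this kind, so they are a basis. Hence $\tau_k(T)$ is a rational linear form in the coordinates at the interior points of $T$. Put $m=\lfloor(n-1)/2\rfloor$. The forms $\tau_1,\ldots,\tau_m$ are linearly independent, because they involve disjoint non-empty sets of symbols.

\begin{lemma}\label{codim-lem}
Let $W_0\subset W$ be the subspace on which $\tau_k(T)$ is independent of the triangle $T$, for each $1\leq k\leq m$. Then $W_0$ is rational and has codimension $(4g-5)m$.
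\end{lemma}

\begin{proof}
The subspace is cut out by the forms $\sum_T\phi_T(T)$, where each $\phi_T$ lies in the span of $\tau_1,\ldots,\tau_m$ and $\sum_T\phi_T=0$. The tuples $(\phi_T)$ form a space of dimension $(4g-5)m$. So it suffices to show that if such a form vanishes on $W$, then every $\phi_T$ is zero.

A form vanishing on $W$ equals $\sum_kf(k)\bigl(s_k(p_1)-s_{n-k}(p_2)\bigr)$ for some function $f$. A triangle has three spikes and $\gamma$ has two sides, so some leaf has both ends on the same side. Our form does not involve the coordinates on that leaf, which forces $f(k)+f(n-k)=0$ for all $k$. The form is then
\[
\sum_kf(k)\bigl(s_k(p_1)+s_k(p_2)\bigr).
\]
Its coefficient at the interior point $(a,b,c)$ is $f(n-a)+f(n-b)+f(n-c)$, in every triangle. So all the $\phi_T$ are equal. As their sum is zero, they vanish.
\end{proof}

The linear relations among triangle invariants met in this proof were studied by Bonahon--Dreyer \cite{BD2}.

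\begin{proposition}\label{lam-prop}
Let $x\in\ol\cP$. If the current $\mu_{\Lambda_x}$ is of type $(3)$ in Theorem \ref{bipp-thm}, then $x\in W_0$.
\end{proposition}

\begin{proof}
Fix $k$, a triple $\theta_0\in\Theta$ and a point $x_0\in\cP_1$. Let $\rho_j=\rho(x_0+jx)$, and let $\tau_k^{(j)}$ be the corresponding function on $\Theta$. By \eqref{ray}, the currents $\mu_{\rho_j}/j$ converge to $\mu=\mu_{\Lambda_x}$.

Any triple can be joined to $\theta_0$ by finitely many moves of one entry at a time. So \eqref{variation} shows that the functions $\bigl(\tau_k^{(j)}-\tau_k^{(j)}(\theta_0)\bigr)/j$ are pointwise bounded. Let $\tau$ be their limit along a non-principal ultrafilter. For a compact box $Q$ we have $\limsup\mu_{\rho_j}(Q)/j\leq\mu(Q)$, so $(\tau,\mu)$ satisfies \eqref{variation}. By Lemma \ref{constant-lem}, $\tau$ is constant. On the other hand, for triangles $T,T'$ of $\cT$, the difference $\tau(T)-\tau(T')$ is the value at $x$ of the linear form $\tau_k(T)-\tau_k(T')$.
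\end{proof}

\section{The Domain of Discontinuity}

In this section $n\geq3$.

\begin{theorem}\label{main-thm}
The set $\{x\in\ol\cP\mid\Lambda_x\notin\cL^+\}$ lies in a countable union of rational subspaces of codimension $n-1$ in $W$, and it contains one such subspace. Consequently $\nu(\cL\setminus\cL^+)=0$, and $\Omega$ is connected and dense in $\partial\Hit$.
\end{theorem}

\begin{proof}
By Theorem \ref{bipp-thm} and Proposition \ref{lam-prop}, the set lies in $W_0\cup\bigcup_\eta Z_\eta$, where $\eta$ runs over the simple closed geodesics. Each $Z_\eta$ spans a rational subspace of codimension at least $n-1$, by Proposition \ref{curve-prop}. By Lemma \ref{codim-lem}, the codimension of $W_0$ is
\[
(4g-5)m\geq3\lfloor(n-1)/2\rfloor\geq n-1.
\]
The set contains $Z_\gamma$. This proves the first statement, and Theorem \ref{measure-thm} then gives $\nu(\cL\setminus\cL^+)=0$.

Now take $\gamma$ non-separating, and let $\mathcal G$ be the complement in $\cP$ of the countably many subspaces. It is dense in $\ol\cP$. The subspaces have codimension at least $2$. So for $x\in\mathcal G$, the segment from $x$ to almost every point of $\cP$ misses all of them. Hence $\mathcal G$ is path connected. By Theorem \ref{onto-thm}, $\Lambda(\mathcal G)$ is a connected subset of $\cL^+$ that is dense in $\cL$. Therefore $\cL^+$ is connected and dense, and so is $\Omega$.
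\end{proof}

\begin{proof}[Proof of Corollary \ref{intro-cor}]
For $\xi\in\cY$, let $N(\xi)$ be the number of $\varphi\in\Mod$ with $\|\varphi\xi\|\leq1$. Put $f(\xi)=1/N(\xi)$ if $\|\xi\|\leq1$, and $f(\xi)=0$ otherwise. By unfolding, the orbifold volume in (1) equals $L^D\int f\,d\nu_L$.

Let $\xi\in\cL^+$. By Remark \ref{uniform}, all $\xi'$ near $\xi$ have $\ell_{\xi'}$ bounded below by a fixed multiple of hyperbolic length. Only finitely many mapping classes keep the hyperbolic length of the filling system $\Phi$ below a given bound. So a single finite set of mapping classes accounts for $N(\xi')$, for all $\xi'$ near $\xi$. The sets $\{\|\varphi\xi\|=1\}$ are $\nu$-null, by homogeneity.

By Theorem \ref{main-thm}, the bounded and compactly supported function $f$ is therefore continuous at $\nu$-almost every point. It is also positive almost everywhere on $\{\|\xi\|\leq1\}$. Weak convergence gives $\int f\,d\nu_L\to\int f\,d\nu\in(0,\infty)$, which proves (1).

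For (2), the entropy $h(\xi)$ is the exponential growth rate of the number of conjugacy classes with $\ell_\xi\leq R$, and the entropy of $\rho$ is $h(\lambda_\rho)$. If $x\in\cP$ lies in no proper rational subspace, then $\Lambda_x\in\cL^+$ by Theorem \ref{main-thm}. So $\ell_{\Lambda_x}$ is comparable to hyperbolic length, and $0<h(\Lambda_x)<\infty$. Since $\lambda_{\rho(Lx)}/L\to\Lambda_x$, Remark \ref{uniform} gives $L\,h(\lambda_{\rho(Lx)})\to h(\Lambda_x)$.
\end{proof}

\begin{remark}
The proof of (1) shows that almost every orbit in $\cL$ meets each compact set in finitely many points. So the ergodic components of $\nu$ are single orbits, whereas for $n=2$ the measure $\nu$ is itself ergodic.
\end{remark}

Our argument covers only $\PSL_n(\R)$. For representations into $\mathrm{PSp}_{2n}(\R)$, for example, the functions $\tau_k$ vanish identically, and Section \ref{triple} gives no information.

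\begin{question}
For a split simple real group of rank $r\geq2$, does the complement of the domain of discontinuity in the boundary of the Hitchin component have codimension $r$?
\end{question}

\end{document}
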